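\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\Dtop}{\mathcal{D}^{\mathrm{top}}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
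\newcommand{\hAut}{\operatorname{hAut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\bP}{\operatorname{bP}}
\newcommand{\tSp}{\widetilde{\operatorname{Sp}}}
\newcommand{\GO}{\mathrm{G}/\mathrm{O}}

\begin{document}

\title[Mapping class groups of manifolds with finite fundamental group]{Arithmeticity of mapping class groups of manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Sullivan's arithmeticity theorem for mapping class groups of simply connected manifolds does not extend to finite fundamental groups. In every even dimension at least $6$, we find manifolds with finite fundamental group whose smooth and topological mapping class groups contain elements of infinite order that die in every finite quotient. In dimensions $4k+2$ this happens for every nontrivial finite group. For pseudoisotopy classes of diffeomorphisms of oriented manifolds of genus at least $3$, we compute the rank of the group of these elements and prove that it is the only obstruction to arithmeticity. The examples come from comparing equivariant signatures of manifold bundles over surfaces with those of local systems.
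\end{abstract}

\maketitle

A theorem of Sullivan \cite{Sullivan} says that the mapping class group $\pi_0\Diff(M)$ of a closed simply connected manifold of dimension at least $6$ is commensurable with an arithmetic group. Here and below, \emph{commensurability} is the equivalence relation generated by homomorphisms with finite kernel and image of finite index. That finite kernels have to be allowed was shown by Krannich--Randal-Williams \cite{KRW}, who found simply connected manifolds whose mapping class groups are not residually finite. Mezher \cite{Mezher} later proved that this defect disappears for homeomorphisms of smooth $2$-connected manifolds.

The next case to consider is that of a finite fundamental group. Triantafillou \cite{Tri94,Tri99} stated an extension of Sullivan's theorem to this case, for the group $\cD(M)$ of pseudoisotopy classes of diffeomorphisms. Bustamante--Krannich--Kupers \cite{BKK} pointed out problems with the proof. They established the corresponding statement for simple homotopy self-equivalences and recovered the consequence that $\pi_0\Diff(M)$ is of type $F_\infty$, but to our knowledge the arithmeticity of $\cD(M)$ and $\pi_0\Diff(M)$ has remained undecided.

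We show that the extension is false, and we determine when it holds. Throughout, $M$ is a closed, connected, oriented, smooth manifold of dimension $d\ge6$ with finite fundamental group $\pi$. The answer depends on the number
\[r_d(\pi)=\begin{cases}
\#\{\text{nontrivial irreducible real representations of }\pi\}&\text{if }d\equiv2\ (\mathrm{mod}\ 4)\\
\#\{\text{irreducible real representations of }\pi\text{ of complex type}\}&\text{if }d\equiv0\ (\mathrm{mod}\ 4)\\
0&\text{if }d\text{ is odd.}\end{cases}\]
For $d=2n$, the \emph{genus} $g(M)$ is the largest $g$ such that $W_g=\sharp^g(S^n\times S^n)$ is a connected summand of $M$. We write $\Dtop(M)$ for the group of pseudoisotopy classes of homeomorphisms.

\begin{bigthm}\label{thm:A}\
\begin{enumerate}
\item If $r_d(\pi)>0$ and $g(M)\ge3$, then none of the groups
\[\pi_0\Diff(M),\quad\cD(M),\quad\pi_0\Homeo(M),\quad\Dtop(M)\]
is commensurable with a residually finite group. In particular, none of them is commensurable with an arithmetic group.
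\item If $r_d(\pi)=0$, then $\cD(M)$ is commensurable with an arithmetic group. The same holds for $\pi_0\Diff(M)$ if, in addition, $\pi_2M$ is finite.
\end{enumerate}
\end{bigthm}

\begin{nrem}
For $d\equiv2\ (\mathrm{mod}\ 4)$, the number $r_d(\pi)$ vanishes only for the trivial group. In these dimensions and in genus at least $3$, Sullivan's theorem thus holds for $M$ if and only if $M$ is simply connected. A concrete counterexample is $(\bR P^3\times S^3)\,\sharp\,W_3$. For $d\equiv0\ (\mathrm{mod}\ 4)$, the number vanishes if and only if every element of $\pi$ is conjugate to its inverse.
\end{nrem}

\begin{nrem}
Two cases are not covered by Theorem~\ref{thm:A}: manifolds of genus at most $2$ with $r_d(\pi)>0$, and isotopy (as opposed to pseudoisotopy) classes when $r_d(\pi)=0$ and $\pi_2M$ is infinite.
\end{nrem}

\subsection*{Finite residuals}
The \emph{finite residual} $\fr(G)$ of a group $G$ is the intersection of its subgroups of finite index. It is finite if $G$ is commensurable with a residually finite group, so the first part of Theorem~\ref{thm:A} follows from the following computation.

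\begin{bigthm}\label{thm:B}
The finite residuals of $\pi_0\Diff(M)$ and $\cD(M)$ are finitely generated abelian groups, and that of $\cD(M)$ has rank at most $r_d(\pi)$. If $d$ is even and $g(M)\ge3$, then this rank equals $r_d(\pi)$, and $\fr(\pi_0\Diff(M))$ contains a free abelian group of rank $r_d(\pi)$ that injects into $\Dtop(M)$.
\end{bigthm}

The genus assumption is satisfied by many algebraic varieties.

\begin{bigcor}\label{cor:C}
Every nontrivial finite group is the fundamental group of a smooth complex projective threefold whose smooth and topological mapping class groups are not commensurable with any residually finite group.
\end{bigcor}

\subsection*{Signatures of bundles over surfaces}
The idea behind the lower bound in Theorem~\ref{thm:B} comes from work of Krannich--Reinhold \cite{KR}. They observed that the total space of a smooth $W_g$-bundle over a surface lifts to highly connected bordism. This forces its signature to be highly divisible, although local systems of lattices, and even topological bundles, realize signature $8$. The difference has to be absorbed by the kernel of the action of the mapping class group on homology. The examples of \cite{KRW} arise from combining a discrepancy of this kind with a theorem of Deligne \cite{Deligne} on central extensions of $\Sp_{2g}(\bZ)$.

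In Section~\ref{sec:signatures}, we make the same comparison with the bordism group of $B\pi$ in place of highly connected bordism. The resulting constraints on equivariant signatures are linear equations rather than congruences, and they hold for topological bundles as well. This is why the finite residual becomes infinite and survives to homeomorphisms. Unlike for $W_g$, no explicit description of the mapping class group is available here, so in Section~\ref{sec:extensions} we extend Deligne's theorem from central extensions to extensions with virtually polycyclic kernel.

\subsection*{Passing to the universal cover}
The upper bound and the second part of Theorem~\ref{thm:A} come from a comparison with the universal cover $\tM$. Let $\Gamma_\pi$ and $\cD_\pi$ be the groups of orientation-preserving $\pi$-equivariant diffeomorphisms of $\tM$ up to equivariant isotopy and pseudoisotopy, respectively, and let $\Dtop_\pi$ be the analogue of $\cD_\pi$ for homeomorphisms. A homeomorphism of $M$ has an equivariant lift precisely if it induces an inner automorphism of $\pi$, and two such lifts differ by a central deck transformation. Since pseudoisotopies lift as well, the homomorphisms
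\begin{equation}\label{eq:descend}
\Gamma_\pi\to\pi_0\Diff(M),\qquad\cD_\pi\to\cD(M),\qquad\Dtop_\pi\to\Dtop(M)
\end{equation}
have finite kernel and image of finite index.

\begin{bigthm}\label{thm:D}
The image of the forgetful homomorphism $\cD_\pi\to\cD(\tM)$ is commensurable with an arithmetic group. Its kernel has a finitely generated abelian subgroup of finite index, of rank at most $r_d(\pi)$.
\end{bigthm}

The proof is given in Section~\ref{sec:cover}. It uses surgery theory in the manner of \cite{Sullivan,Tri99,BKK}, and its treatment of Whitehead torsion parallels that of \cite{BKK}. The remaining results are deduced in Section~\ref{sec:residuals}.

\section{Multisignatures of bundles over surfaces}\label{sec:signatures}
This section has two aims. We first show that the equivariant signatures of bundles over surfaces satisfy linear relations. We then construct groups of diffeomorphisms whose actions on homology give local systems that violate them.

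\subsection{Free actions}
Let $\Irr$ be the set of irreducible complex characters of $\pi$, and write $W[\chi]$ for the $\chi$-isotypic component of a complex representation $W$. If $W$ is finite-dimensional and carries an invariant $(-1)^k$-hermitian form $h$, its \emph{multisignature} is the function
\[\Irr\to\bQ,\qquad\chi\mapsto\chi(1)^{-2}\cdot\operatorname{sign}\big(i^kh|_{W[\chi]}\big).\]
Sesquilinear forms are taken to be linear in the second variable. The multisignature of a compact oriented $2k$-manifold with an orientation-preserving $\pi$-action is that of the intersection form on $\oH_k(-;\bC)$. It satisfies Novikov additivity, and it is an equivariant bordism invariant of closed manifolds. The following fact is classical (cf.\ \cite[Ch.\,13B, 14B]{WallBook}).

\begin{lem}\label{lem:free}
A closed oriented topological $2k$-manifold with a free orientation-preserving $\pi$-action has constant multisignature.
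\end{lem}
\begin{proof}
The multisignature defines a homomorphism $\Omega^{\mathrm{STop}}_{2k}(B\pi)\to\bQ^{\Irr}$. Oriented topological bordism is a homology theory \cite{KS,FQ} and $B\pi$ is rationally acyclic, so it suffices to consider trivial covers $\pi\times E$. For these, the intersection form is the tensor product of the standard inner product on $\bC\pi$ with the form of $E$. The claim follows as $\dim\bC\pi[\chi]=\chi(1)^2$.
\end{proof}

\subsection{Local systems and bundles}
For the rest of this section, let $d=2n$. Put $H=\oH_n(\tM;\bQ)$, and let $U$ be the discrete group of $\pi$-equivariant isometries of the intersection form on $H$. A map $S\to BU$ from a closed oriented surface defines a local system with fiber $H\otimes\bC$, whose first homology carries a $\pi$-invariant $(-1)^{n+1}$-hermitian form. The multisignature of this form is a bordism invariant of the map (see \cite{MeyerThesis}), so we obtain homomorphisms
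\[\sigma\colon\oH_2(U;\bQ)\to\bQ^{\Irr}\qquad\text{and}\qquad\bar\sigma\colon\oH_2(U;\bQ)\to\bQ^{\Irr}/\{\text{constants}\}.\]

\begin{prop}\label{prop:relations}
The homomorphism $\bar\sigma$ vanishes on the image of $\oH_2(\Dtop_\pi;\bQ)$.
\end{prop}
\begin{proof}
Every integral class is represented by a closed connected oriented surface $S$ with a homomorphism $\pi_1S\to\Dtop_\pi$. Let $S_0\subset S$ be the complement of an open disk. Choosing homeomorphisms that represent the images of free generators of $\pi_1S_0$, we obtain an $\tM$-bundle over $S_0$ with a free fiberwise $\pi$-action. Its monodromy around $\partial S_0$ is equivariantly pseudoisotopic to the identity, so the boundary of the total space is equivariantly homeomorphic to $\tM\times S^1$. Gluing in $\tM\times D^2$ gives a closed oriented topological $(2n+2)$-manifold $E$ with a free $\pi$-action.

A pseudoisotopy $F$ is homotopic relative to the boundary to the level-preserving map $(x,t)\mapsto(\mathrm{pr}_1F(x,t),t)$, so the gluing map is equivariantly homotopic to a fiber homotopy equivalence over $S^1$. Hence $E$ is equivariantly homotopy equivalent to the total space of a fibration over $S$ with fiber $\tM$ and the given monodromy on homology. The Serre spectral sequence of this fibration splits into isotypic components. Applying the argument of Chern--Hirzebruch--Serre and Meyer \cite{CHS,MeyerThesis} to each of them shows that the multisignature of $E$ is $\pm\sigma([S])$. It is constant by Lemma~\ref{lem:free}.
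\end{proof}

\begin{rem}
For $n$ odd and $g(M)\ge5$, nonzero constants do occur. By \cite[Thm B]{KR} and the remark following the proof of \cite[Thm A]{KR}, there are $W_5$-bundles over surfaces with nonzero signature and a trivial disk subbundle, and one can take fiberwise connected sums with these.
\end{rem}

\subsection{Symplectic monodromy}\label{sec:symplectic}
We now assume $M=N\sharp W_3$ and set $\varepsilon=(-1)^{n+1}$. Write $W_{3,1}\subset M$ for the punctured summand. Its preimage in $\tM$ is $\pi\times W_{3,1}$, so $\oH_n(\tM;\bZ)$ has an orthogonal summand that is free over $\bZ\pi$ on classes $e_1,e_2,e_3,f_1,f_2,f_3$ with
\[(xe_i)\cdot(yf_j)=\delta_{ij}\langle x,y\rangle\qquad\text{and}\qquad(xe_i)\cdot(ye_j)=(xf_i)\cdot(yf_j)=0\]
for $x,y\in\bZ\pi$. Here $\langle-,-\rangle$ is the inner product for which $\pi$ is orthonormal.

Let $x\mapsto\bar x$ be the anti-involution of $\bQ\pi$ that inverts group elements. We call $\theta\in\bQ\pi$ \emph{admissible} if it is nonzero and central and satisfies $\bar\theta=\varepsilon\theta$. The ideal $I_\theta=\theta\cdot\bQ\pi$ is then a direct factor of $\bQ\pi$, in which $\theta$ has an inverse $\theta^{-1}$, and this inverse is again admissible. Let $a_1,a_2,a_3,b_1,b_2,b_3$ be a symplectic basis of $(\bQ^6,\omega)$, and consider the equivariant embedding
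\[I_\theta\otimes\bQ^6\to H,\qquad x\otimes a_i\mapsto xe_i,\quad x\otimes b_i\mapsto x\theta f_i.\]
Since $\langle x,y\theta\rangle=\varepsilon\langle y,x\theta\rangle$, the intersection form pulls back to the nondegenerate form $\beta\otimes\omega$, where $\beta(x,y)=\langle x,y\theta\rangle$. Acting on the factor $\bQ^6$, and by the identity on the orthogonal complement, we obtain an injection
\[\iota_\theta\colon\Sp_6(\bZ)\to U.\]
The element $\theta$ acts on $\bC\pi[\chi]$ by a scalar $\theta_\chi$, and $i^{n+1}\theta_\chi$ is real. We denote its sign by $s_\theta(\chi)\in\{0,\pm1\}$.

\begin{lem}\label{lem:signs}\
\begin{enumerate}
\item If $\Lambda\le\Sp_6(\bZ)$ has finite index, then the image of $\sigma\circ(\iota_\theta)_*\colon\oH_2(\Lambda;\bQ)\to\bQ^{\Irr}$ is $\bQ\cdot s_\theta$.
\item The functions $s_\theta$ span a subspace of dimension $r_d(\pi)$ in $\bQ^{\Irr}/\{\text{constants}\}$.
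\end{enumerate}
\end{lem}
\begin{proof}
Constant local systems have vanishing signature, so only $I_\theta\otimes\bQ^6$ contributes to $\sigma$. For $\theta_\chi\neq0$, the form $\beta$ on $\bC\pi[\chi]$ is $\theta_\chi$ times a positive definite form of rank $\chi(1)^2$. It follows that $\sigma\circ(\iota_\theta)_*$ is the product of $s_\theta$ with the usual signature of symplectic local systems. The latter is nonzero on $\oH_2(\Sp_6(\bZ);\bQ)$ by \cite{Meyer}, and hence on $\oH_2(\Lambda;\bQ)$ by transfer. This proves (i).

For (ii), note that $\theta\mapsto(\chi\mapsto i^{n+1}\theta_\chi)$ is an isomorphism from the central elements of $\bR\pi$ with $\bar\theta=\varepsilon\theta$ to the real functions on $\Irr$ with $\phi(\bar\chi)=\varepsilon\phi(\chi)$. Rational elements are dense in the source. So for $n$ odd, every even function with values $\pm1$ is of the form $s_\theta$. For $n$ even, the same holds for every nonzero odd function with values $\pm1$ on the non-real characters. The $s_\theta$ therefore span the even, respectively odd, functions, and modulo constants these spaces have dimension $r_d(\pi)$.
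\end{proof}

Call an element of $U$ \emph{realizable} if it is induced by a class in $\Gamma_\pi$ that acts trivially on $\oH_k(\tM;\bQ)$ for $k\neq n$. The realizable elements form a subgroup.

\begin{lem}\label{lem:realize}
For every admissible $\theta$, there is a subgroup $\Lambda\le\Sp_6(\bZ)$ of finite index such that $\iota_\theta(\Lambda)$ consists of realizable elements.
\end{lem}
\begin{proof}
All maps in this proof are $\pi$-equivariant, fix $\oH_n(\widetilde N;\bQ)$, and fix the basis vectors that are not mentioned. For a $(3\times3)$-matrix $Y$ over $\bZ\pi$, define $u(Y)$ by
\[f_i\mapsto f_i+\textstyle\sum_j\big(Y_{ij}+\varepsilon\overline{Y_{ji}}\big)e_j\qquad(i=1,2,3).\]
Note that $u(Y+Y')=u(Y)u(Y')$. We claim that every $u(Y)$ is realizable.

Every isometry of $\oH_n(W_{3,1};\bZ)$ that preserves the standard quadratic refinement is induced by a diffeomorphism fixing the boundary \cite[Thm 2]{Kreck}, which we may extend by the identity and lift to $\tM$. For $i\neq j$ and the elementary matrix $E_{ij}$, this shows that $u(E_{ij})$ is realizable, and so are
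\[\gamma_{ij}\colon\ e_j\mapsto e_j+e_i,\ \ f_i\mapsto f_i-f_j\qquad\text{and}\qquad w\colon\ e_k\mapsto f_k,\ \ f_k\mapsto(-1)^ne_k\quad(k=1,2,3).\]
Next, write $M=N'\sharp(S^n\times S^n)$ using the $j$th summand, and drag the disk at which the sum is formed around a loop in $N'$. Since $N'$ is orientable, we can arrange that the disk returns to its original parametrization. The resulting diffeomorphism of $N'$ extends to $M$ by the identity. Its lift to $\widetilde{N'}$ that is obtained by lifting the isotopy acts trivially on homology and translates the preimages of the disk by the class of the loop. Hence the map $\delta_{j,t}\colon e_j\mapsto te_j$, $f_j\mapsto tf_j$ is realizable for every $t\in\pi$. The claim now follows from the identities
\[\delta_{j,t}\,u(E_{ij})\,\delta_{j,t}^{-1}=u(tE_{ij})\qquad\text{and}\qquad\gamma_{ij}\,u(tE_{ij})\,\gamma_{ij}^{-1}=u(tE_{ij}+tE_{ii}).\]

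Choose $m>0$ with $m\theta,m\theta^{-1}\in2\cdot\bZ\pi$. For a symmetric integral matrix $B$, we have
\[\iota_\theta\begin{pmatrix}1&mB\\0&1\end{pmatrix}=u\big(\tfrac m2\theta^{-1}B\big)\qquad\text{and}\qquad\iota_\theta\begin{pmatrix}1&0\\mB&1\end{pmatrix}=w\,u\big((-1)^n\tfrac m2\theta B\big)\,w^{-1}.\]
Let $\Lambda$ be the group generated by these symplectic matrices. It contains the root elements $x_\alpha(m)$ for the roots $\alpha=\pm(\lambda_i+\lambda_j)$ and $\pm2\lambda_i$ of $\Sp_6$. For distinct $i,j,k$, the commutator of $x_{\lambda_i+\lambda_k}(m)$ and $x_{-\lambda_k-\lambda_j}(m)$ is $x_{\lambda_i-\lambda_j}(\pm m^2)$. So $\Lambda$ contains $x_\alpha(m^2)$ for every root $\alpha$, and these elements generate a subgroup of finite index by a theorem of Tits \cite{Tits}.
\end{proof}

\section{Mapping classes and their lifts to the universal cover}\label{sec:cover}
In this section $d$ may have either parity. We prove Theorem~\ref{thm:D} and deduce that the kernel of the action of $\Gamma_\pi$ on homology is virtually polycyclic. Recall that virtually polycyclic groups are closed under subgroups, quotients, and extensions, that they are residually finite, and that they are finite if all their elements have finite order.

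\subsection{Results of Sullivan and Wall}
We use Sullivan's theorem in the following form, which is what its proof provides \cite[Thms 6.1, 10.3, 13.3]{Sullivan}. The first assertion is due to Cerf \cite{Cerf}.

\begin{thm}[Cerf, Sullivan]\label{thm:Sullivan}
We have $\pi_0\Diff(\tM)=\cD(\tM)$. There is a linear algebraic group $\mathbf A$ over $\bQ$, an algebraic representation of $\mathbf A$ on $\oH_*(\tM;\bQ)$ with unipotent kernel, and a homomorphism $\psi\colon\cD(\tM)\to\mathbf A(\bQ)$ with finite kernel and arithmetic image that is compatible with the actions on homology.
\end{thm}

We also need the rational computation of the surgery groups of $\pi$ \cite[Ch.\,13A]{WallBook}.

\begin{thm}[Wall]\label{thm:Wall}
The group $L^s_m(\bZ\pi)$ is finitely generated, and it is finite for $m$ odd. For $m=2k$, the multisignature $L^s_m(\bZ\pi)\to\bQ^{\Irr}$ has finite kernel, and its image spans the functions with $\phi(\bar\chi)=(-1)^k\phi(\chi)$.
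\end{thm}

In particular, $r_d(\pi)$ is the rank of $L^s_{d+2}(\bZ\pi)/L_{d+2}(\bZ)$. Let $L'\le L^s_{d+1}(\bZ\pi)$ be the subgroup of elements with constant multisignature if $d$ is odd, and the whole group if $d$ is even. By Theorem~\ref{thm:Wall}, it contains $L_{d+1}(\bZ)$ with finite index.

\begin{lem}\label{lem:obstruction}
Let $W\to M\times[0,1]$ be a degree one normal map whose two ends are simple homotopy equivalences $M\to M$ that admit equivariant lifts to $\tM$. Then its surgery obstruction lies in $L'$.
\end{lem}
\begin{proof}
We may assume that $d$ is odd. The multisignature of the obstruction is that of the induced $\pi$-cover of $W$. Both ends of this cover are equivariantly diffeomorphic to $\tM$. Gluing them together does not change the multisignature, so Lemma~\ref{lem:free} applies.
\end{proof}

\subsection{Equivariant homotopy equivalences}
Let $\cE$ be the group of homotopy classes of self-equivalences of $\tM$, and let $\cE_\pi$ be its equivariant analogue. Mapping spaces are based at the identity, and $\pi$ acts on them by conjugation.

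\begin{lem}\label{lem:homotopy}\
\begin{enumerate}
\item The homomorphism $\cE_\pi\to\cE$ has finite kernel, and its image has finite index in the centralizer of the deck transformations.
\item The homomorphism $\pi_1\Map_\pi(\tM,\tM)\to\big(\pi_1\Map(\tM,\tM)\big)^\pi$ has finite cokernel.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be the $(d+2)$nd Postnikov section of $\tM$. The $\pi$-action induces a map $\alpha\colon B\pi\to B\hAut(P)$. As $\tM$ is a free $\pi$-CW complex of dimension $d$, the groups $\pi_0$ and $\pi_1$ of its spaces of self-equivalences and of equivariant self-equivalences agree with those of $\hAut(P)$ and $\hAut(P)^{h\pi}$, respectively. The groups $\pi_j\hAut(P)$ for $j\ge1$ are finitely generated abelian, and almost all of them vanish. Hence the groups $\oH^i(\pi;\pi_j\hAut(P))$ are finite for $i,j\ge1$. The homotopy fixed point spectral sequence now gives (ii) and the finiteness of the kernel in (i).

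For the same reason, obstruction theory shows that there are only finitely many based homotopy classes of maps $B\pi\to B\hAut(P)$ that agree with $\alpha$ on fundamental groups. The centralizer acts on this finite set. The stabilizer of $\alpha$ is the image of $\pi_1(\Map(B\pi,B\hAut(P)),\alpha)=\cE_\pi$.
\end{proof}

\subsection{Diffeomorphisms homotopic to the identity}
Let $\cS$ be the smooth simple structure group of $M\times[0,1]$ relative to the boundary. By the $s$-cobordism theorem, its elements are represented by homotopies from the identity of $M$ to a diffeomorphism. Lifting these homotopies to $\tM$ gives the first of the following exact sequences of groups, and the second one is the surgery sequence (see \cite[Ch.\,10]{WallBook} and \cite{WW}):
\begin{gather*}
\pi_1\Map_\pi(\tM,\tM)\longrightarrow\cS\overset{\partial}{\longrightarrow}\cD_\pi\longrightarrow\cE_\pi,\\
L^s_{d+2}(\bZ\pi)\longrightarrow\cS\longrightarrow[\Sigma M_+,\GO]\longrightarrow L^s_{d+1}(\bZ\pi).
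\end{gather*}
It follows that $J=\partial(\cS)$ is polycyclic. The image $L\le J$ of $L^s_{d+2}(\bZ\pi)$ is an abelian normal subgroup. Its rank is at most $r_d(\pi)$, because $L_{d+2}(\bZ)$ acts through the finite group $\bP_{d+2}$ \cite{KM}. Put
\[\cN=[\Sigma M_+,\GO]\otimes\bQ\cong\textstyle\bigoplus_{i\ge1}\oH^{4i-1}(M;\bQ),\]
and let $\cN''\subseteq\cN'\subseteq\cN$ be the subspaces spanned by the images of $\pi_1\Map_\pi(\tM,\tM)$ and $\cS$. The normal invariant induces a homomorphism
\[\nu\colon J\to V=\cN'/\cN''\]
whose image spans $V$. The same constructions apply to the manifold $\tM$ and the trivial group, and we mark the results with a tilde. Thus $\widetilde J$ is the kernel of $\cD(\tM)\to\cE$. By naturality, $\tilde\nu\colon\widetilde J\to\widetilde V$ is equivariant for the action of the deck transformations, and it is compatible with $\nu$.

\begin{lem}\label{lem:normal}\
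\begin{enumerate}
\item The kernel of $\nu$ contains $L$ with finite index, and the kernel of $\tilde\nu$ is finite.
\item Passing to the universal cover induces an isomorphism $V\cong\widetilde V^\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\nu(\partial s)=0$. Then some positive power of $s$ has the same rational normal invariant as an element $b$ coming from $\pi_1\Map_\pi(\tM,\tM)$, say $s^k$. A further power of $s^kb^{-1}$ has trivial normal invariant, so a power of $\partial s$ lies in $L$. Thus $\ker(\nu)/L$ is a polycyclic torsion group, hence finite. The same argument applies to $\tM$, for which $\widetilde L$ is finite. This proves (i).

Pullback identifies $\cN$ with $\widetilde\cN^\pi$. The subspace $\cN'$ is the kernel of the rationalized surgery obstruction. For $d$ even, this obstruction vanishes on both $\cN$ and $\widetilde\cN$. For $d$ odd, Lemma~\ref{lem:obstruction} and Theorem~\ref{thm:Wall} show that it is detected by the constant value of its multisignature, which is $|\pi|^{-1}$ times the signature of the obstruction of the lifted normal map. So $\cN'=(\widetilde\cN')^\pi$ in both cases. Taking $\pi$-invariants is exact on rational representations, so Lemma~\ref{lem:homotopy} (ii) gives $\cN''=(\widetilde\cN'')^\pi$, and (ii) follows.
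\end{proof}

\subsection{The image and the kernel}
For a homotopy class of self-equivalences $h$ of $\tM$ that acts $\pi$-linearly on homology, set
\[\delta(h)=\Big(\textstyle\prod_k\det\big(h_*|\oH_k(\tM;\bC)[\chi]\big)^{(-1)^k}\Big)_{\chi\in\Irr}\in(\bC^\times)^{\Irr}.\]
The torsion of the induced map on cellular chains defines a homomorphism $\tau\colon\cE_\pi\to K_1(\bZ\pi)$. On $\cE_\pi$, the invariant $\delta$ is the composition of $\tau$ with the homomorphism $K_1(\bZ\pi)\to(\bC^\times)^{\Irr}$ given by determinants on isotypic components. The latter has finite kernel, since $K_1(\bZ\pi)$ is finitely generated and $SK_1(\bZ\pi)$ is finite \cite[Ch.\,2]{Oliver}.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $K$ and $I$ be the kernel and the image of $\cD_\pi\to\cD(\tM)$. By Lemma~\ref{lem:homotopy} (i), the group $K\cap J$ has finite index in $K$. It lies in $\ker(\nu)$ by Lemma~\ref{lem:normal} (ii), so $K\cap L$ has finite index in $K$ by Lemma~\ref{lem:normal} (i). This proves the claim about the kernel.

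Let $C\le\cD(\tM)$ be the group of orientation-preserving classes $h$ that commute with the classes of the deck transformations and satisfy $\delta(h)=1$. In the notation of Theorem~\ref{thm:Sullivan}, let $\mathbf C\le\mathbf A$ be the subgroup of the centralizer of $\psi(\pi)$ defined by $\delta=1$. These equations are permuted by the Galois group, so $\mathbf C$ is defined over $\bQ$, and $\psi^{-1}(\mathbf C(\bQ))$ is commensurable with an arithmetic subgroup of $\mathbf C$. The group $\psi^{-1}(\mathbf C(\bQ))$ normalizes the finite group $\psi^{-1}(\psi(\pi))$, so it contains $C$ with finite index. It therefore suffices to show that $I\cap C$ has finite index in both $I$ and $C$.

Diffeomorphisms are simple, so $\tau$ takes values in the image of $\pm\pi$ on $\cD_\pi$. Hence $\delta(I)$ is finite, and $I\cap C$ has finite index in $I$. To treat the index in $C$, we consider separately the kernel and the image of $C\to\cE$.

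The kernel is $C\cap\widetilde J$. It is finitely generated, and $\tilde\nu$ maps it to $\widetilde V^\pi$ with finite kernel. It contains the image of $J$, which lies in $I$ and spans $\widetilde V^\pi$ by Lemma~\ref{lem:normal}. So $I\cap C\cap\widetilde J$ has finite index in $C\cap\widetilde J$.

Let $\overline C\le\cE$ be the image. By Lemma~\ref{lem:homotopy} (i), the preimage of $\overline C$ in $\cE_\pi$ maps onto a subgroup of finite index in $\overline C$. On this preimage $\delta$ is trivial, so $\tau$ has finite image. Let $\cE'$ be the finite index subgroup on which $\tau$ vanishes. Its elements $h$ descend to simple self-equivalences of $M$, so it acts on the simple structure set of $M$. We claim that the orbit of the base point is finite. Indeed, each $h$ preserves the rational Pontryagin classes of $\tM$, and hence those of $M$. Its normal invariant thus lies in the torsion subgroup of $[M,\GO]$, which is finite. By Lemma~\ref{lem:obstruction}, two elements of the orbit with the same normal invariant differ by the action of $L'$. The orbits of $L'$ are finite, since its finite index subgroup $L_{d+1}(\bZ)$ acts through $\bP_{d+1}$. This proves the claim.

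Consequently, a finite index subgroup of $\cE'$ consists of classes that are equivariantly homotopic to diffeomorphisms. These diffeomorphisms represent elements of $I\cap C$, so the image of $I\cap C$ has finite index in $\overline C$.
\end{proof}

To pass from pseudoisotopy to isotopy, we use the following theorem \cite{HW,Igusa}, in which $\mathcal C(M)$ denotes the space of smooth pseudoisotopies of $M$.

\begin{thm}[Hatcher--Wagoner, Igusa]\label{thm:HW}
There is an exact sequence
\[\Wh_1^+(\pi;\bZ/2\oplus\pi_2M)\to\pi_0\mathcal C(M)\to\Wh_2(\pi),\]
whose outer terms are quotients of $(\bZ/2\oplus\pi_2M)\otimes\bZ\pi$ and $K_2(\bZ\pi)$, respectively.
\end{thm}

\begin{cor}\label{cor:torelli}
The kernel of $\Gamma_\pi\to\cD_\pi$ is virtually polycyclic, and it is finite if $\pi_2M$ is finite. The kernel $T$ of the action of $\Gamma_\pi$ on $\oH_*(\tM;\bQ)$ is virtually polycyclic.
\end{cor}
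\begin{proof}
The first kernel is a quotient of $\pi_0\mathcal C(M)$. As $\pi_2M$ is finitely generated and $K_2(\bZ\pi)$ is finite \cite[Ch.\,7]{Kuku}, the first claim follows from Theorem~\ref{thm:HW}. The kernel of $\cD_\pi\to\cD(\tM)$ is virtually polycyclic by Theorem~\ref{thm:D}. Finally, by Theorem~\ref{thm:Sullivan}, the image of $T$ in $\cD(\tM)$ maps with finite kernel to an arithmetic subgroup of a unipotent group, which is finitely generated and nilpotent.
\end{proof}

\section{Extensions of symplectic groups}\label{sec:extensions}
This section is purely algebraic. Its goal is Proposition~\ref{prop:extension}, which says that an extension of a finite index subgroup of $\Sp_6(\bZ)$ by a virtually polycyclic group can only lose the second rational homology of that subgroup through its finite residual. We begin with an elementary observation.

\begin{lem}\label{lem:fr}
Every homomorphism $\phi\colon G\to G'$ satisfies $\phi(\fr(G))\subseteq\fr(G')$. Equality holds if $\phi$ has finite kernel and image of finite index.
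\end{lem}
\begin{proof}
The inclusion is clear, as is the fact that a subgroup of finite index has the same finite residual as the ambient group. So let $\phi$ be surjective with finite kernel $F$, and suppose that $\phi(x)\in\fr(G')$. Then $x\in G_0F$ for every normal subgroup $G_0\le G$ of finite index. These subgroups are closed under finite intersections and $F$ is finite, so there is a single $y\in F$ with $x\in G_0y$ for all of them. Thus $xy^{-1}\in\fr(G)$.
\end{proof}

Let $\tSp_6(\bZ)$ be the preimage of $\Sp_6(\bZ)$ in the universal cover of $\Sp_6(\bR)$. It is a central extension of $\Sp_6(\bZ)$ by $\bZ$, whose class we denote by $e$. We rely on the following three results. The first is proved in \cite{Deligne} and the second in \cite[Thm 16.2]{BMS}. The third is the case of degrees at most $2$ of \cite{Borel}, with the range given in \cite{Tshishiku} (see also \cite[Thm 2.3]{KuRW}).

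\begin{thm}[Deligne, Bass--Milnor--Serre, Borel]\label{thm:arithmetic}
Let $\Lambda\le\Sp_6(\bZ)$ have finite index.
\begin{enumerate}
\item The finite residual of $\tSp_6(\bZ)$ contains $2\cdot\bZ$.
\item Every finite-dimensional $\bQ$-representation of $\Lambda$ agrees with an algebraic representation of $\Sp_6$ on a subgroup of finite index.
\item If $W$ is an algebraic representation, then $\oH^1(\Lambda;W)=0$, and the cup product with $e$ is an isomorphism $\oH^0(\Lambda;W)\to\oH^2(\Lambda;W)$.
\end{enumerate}
\end{thm}

By a \emph{Deligne group} we mean a group $\Delta$ together with a homomorphism $\Delta\to\tSp_6(\bZ)$ that has finite kernel and image of finite index. Such a group is finitely generated. By Lemma~\ref{lem:fr} and Theorem~\ref{thm:arithmetic} (i), its finite residual has finite index in the kernel $Z_\Delta$ of $\Delta\to\Sp_6(\bZ)$.

\begin{lem}\label{lem:vanishing}
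If a Deligne group $\Delta$ acts on a finitely generated free abelian group $A$, then $\oH^2(\Delta;A\otimes\bQ)=0$.
\end{lem}
\begin{proof}
By transfer, we may pass to subgroups of finite index in $\Delta$. Since $\GL(A)$ is residually finite, the image of $Z_\Delta$ in it is finite. Since $\GL(A)$ is virtually torsion free, we may assume that $Z_\Delta$ acts trivially. Dividing out a finite normal subgroup does not affect cohomology with rational coefficients, so we may also assume $\Delta\le\tSp_6(\bZ)$. By Theorem~\ref{thm:arithmetic} (ii), we may finally assume that $W=A\otimes\bQ$ is an algebraic representation of the image $\Lambda\le\Sp_6(\bZ)$ of $\Delta$.

Now $\Delta$ is a central extension of $\Lambda$ by an infinite cyclic group, whose rational class is a nonzero multiple of $e$. The claim follows from Theorem~\ref{thm:arithmetic} (iii) and the Gysin sequence
\[\oH^0(\Lambda;W)\to\oH^2(\Lambda;W)\to\oH^2(\Delta;W)\to\oH^1(\Lambda;W).\qedhere\]
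\end{proof}

\begin{lem}\label{lem:lift}
Let $G\to\Delta$ be a surjection onto a Deligne group with virtually polycyclic kernel. Then $G$ has a subgroup that maps to $\Delta$ with finite kernel and image of finite index.
\end{lem}
\begin{proof}
We use induction on the Hirsch length of the kernel $Q$. If $Q$ is finite, then $G$ itself will do. Otherwise, choose a characteristic poly-$\bZ$ subgroup $Q_0\le Q$ of finite index, and let $Q_1$ be the kernel of $Q_0\to\oH_1(Q_0;\bQ)$. Both are normal in $G$, the quotient $A=Q_0/Q_1$ is free abelian of positive finite rank, and $\Delta_0=G/Q_0$ is a Deligne group.

By Lemma~\ref{lem:vanishing}, the extension $G/Q_1$ of $\Delta_0$ by $A$ embeds in $(A\otimes\bQ)\rtimes\Delta_0$, compatibly with the inclusion of $A$ and the projection to $\Delta_0$. As $G/Q_1$ is finitely generated, it lies in $\frac1mA\rtimes\Delta_0$ for some $m>0$, and it has finite index there. Its intersection $\Delta_1$ with the factor $\Delta_0$ therefore has finite index in $\Delta_0$. The preimage of $\Delta_1\le G/Q_1$ in $G$ is an extension of the Deligne group $\Delta_1$ by $Q_1$, to which the induction hypothesis applies.
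\end{proof}

\begin{prop}\label{prop:extension}
Let $\Lambda\le\Sp_6(\bZ)$ have finite index, and let $G\to\Lambda$ be a surjection with virtually polycyclic kernel. Then $\oH_2(G/\fr(G);\bQ)\to\oH_2(\Lambda;\bQ)$ is surjective.
\end{prop}
\begin{proof}
The map is defined because $\Lambda$ is residually finite. Let $\widetilde\Lambda\le\tSp_6(\bZ)$ be the preimage of $\Lambda$. Applying Lemma~\ref{lem:lift} to $G\times_\Lambda\widetilde\Lambda\to\widetilde\Lambda$, we obtain a Deligne group $\Delta$ with a homomorphism $\Delta\to G$ over $\Sp_6(\bZ)$. It induces homomorphisms
\[\Delta/\fr(\Delta)\to G/\fr(G)\to\Lambda.\]
The composition has finite kernel $Z_\Delta/\fr(\Delta)$ and image of finite index, so it is surjective on rational homology.
\end{proof}

\section{Finite residuals of mapping class groups}\label{sec:residuals}
We now combine the results of the previous sections. By Lemma~\ref{lem:fr}, we can work with the equivariant groups in \eqref{eq:descend} instead of their targets.

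\begin{proof}[Proof of Theorem~\ref{thm:B}]
Set $R=\fr(\Gamma_\pi)$, and let $T$ be as in Corollary~\ref{cor:torelli}. The quotient $\Gamma_\pi/T$ acts faithfully on a lattice, so it is residually finite and $R\le T$. The group $T$ is finitely generated and residually finite, so its automorphism group is residually finite \cite{Baumslag}. Hence $R$ acts trivially on $T$ by conjugation. It thus lies in the center of $T$ and is finitely generated abelian. The same argument applies to $\cD_\pi$. Moreover, $\fr(\cD(\tM))$ is finite by Theorem~\ref{thm:Sullivan}, so a finite index subgroup of $\fr(\cD_\pi)$ lies in the kernel of $\cD_\pi\to\cD(\tM)$. By Theorem~\ref{thm:D}, its rank is at most $r_d(\pi)$.

Now let $d=2n$ and $g(M)\ge3$. For an admissible $\theta$, choose $\Lambda$ as in Lemma~\ref{lem:realize}. Let $G_\theta\le\Gamma_\pi$ consist of the classes that act on $H$ by an element of $\iota_\theta(\Lambda)$ and trivially on the rational homology in all other degrees. This is an extension of $\Lambda$ by $T$, and $\fr(G_\theta)\le R$. By Proposition~\ref{prop:extension} and Lemma~\ref{lem:signs} (i), the image of
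\[\oH_2(\Gamma_\pi/R;\bQ)\to\oH_2(U;\bQ)\xrightarrow{\ \bar\sigma\ }\bQ^{\Irr}/\{\text{constants}\}\]
contains the class of $s_\theta$. By Lemma~\ref{lem:signs} (ii), this composition has rank at least $r_d(\pi)$.

Let $\overline\Gamma$ and $\overline R$ be the images of $\Gamma_\pi$ and $R$ in $\Dtop_\pi$. The composition above factors through the middle term of the exact sequence
\[\oH_2(\overline\Gamma;\bQ)\to\oH_2(\overline\Gamma/\overline R;\bQ)\to(\overline R\otimes\bQ)_{\overline\Gamma},\]
and $\bar\sigma$ vanishes on the image of the left term by Proposition~\ref{prop:relations}. Therefore $\overline R$ has rank at least $r_d(\pi)$. So $R$ contains a free abelian group of rank $r_d(\pi)$ that injects into $\Dtop_\pi$, and hence into $\Dtop(M)$. Its image in $\cD_\pi$ has the same rank and lies in $\fr(\cD_\pi)$, which shows that the upper bound is attained.
\end{proof}

\begin{rem}
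The lower bound does not hold without some assumption on the genus. If $M$ is the product of $S^3$ with a $5$-dimensional lens space with fundamental group $\bZ/3$, then $r_8(\pi)=1$. The homology of $\tM$ has rank at most one in each degree, so $T$ has finite index in $\Gamma_\pi$. The mapping class group is thus virtually polycyclic, and its finite residual is trivial.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The homomorphism $\pi_0\Diff(M)\to\Dtop(M)$ factors through each of the four groups in (i). By Theorem~\ref{thm:B} and Lemma~\ref{lem:fr}, each of them has an infinite finite residual, and by the same lemma this property is invariant under commensurability. This proves (i). If $r_d(\pi)=0$, then the kernel in Theorem~\ref{thm:D} is finite, so $\cD_\pi$ is commensurable with an arithmetic group. If $\pi_2M$ is finite as well, then $\Gamma_\pi$ is commensurable with $\cD_\pi$ by Corollary~\ref{cor:torelli}. This proves (ii).
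\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Serre's construction \cite{Serre}, there is a smooth complex projective fourfold $Z$ with the given fundamental group. Fix a point $z\in Z$ and a very ample line bundle whose sections generate the $7$-jets at $z$. Choose a section $s$ whose $7$-jet at $z$ is $x_1^7+x_2^2+x_3^2+x_4^2$ in some local coordinates, and a section $s'$ that is transverse to zero and satisfies $s'(z)\neq0$. The function $s/s'$ has an $A_6$-singularity at $z$.

For small $t\neq0$, the zero locus $M$ of $s-ts'$ is smooth, has the same fundamental group as $Z$ by the Lefschetz theorem, and contains the Milnor fiber of $s/s'$ at $z$. This Milnor fiber is a $6$-dimensional handlebody with one $0$-handle and six $3$-handles, and its intersection form is unimodular. By Wall's classification \cite{Wall62}, it is diffeomorphic to $W_{3,1}$. So $g(M)\ge3$, and Theorem~\ref{thm:A} applies.
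\end{proof}

\end{document}
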